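\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\qed}{\hfill\vrule height6pt width6pt depth0pt \medskip}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dev}{\operatorname{dev}}
\title{Sharp rates of convergence for random Young tableaux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\paragraph{Abstract.} We determine how far a uniform random Young tableau is from its limit surface. For the $n\times n$ square, the largest error in the limit shape theorem of Pittel and Romik has order exactly $n^{-1/2}$. On a compact part of the interior it is asymptotic to an explicit constant times $(\log n)/n$.

These statements come from results that hold for every shape. If a diagram has $N$ cells and its Durfee square has side $d$, then with high probability the height function of a random tableau lies at uniform distance $(\sqrt2/\pi+o(1))\log d+O(\log\log N)$ from its deterministic counterpart. At each point the difference has a Gaussian tail bound with variance $O(\log 2d)$. No assumption is made on the diagram.

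\tableofcontents

\section{Introduction}

\subsection{Random square Young tableaux}

A \emph{Young tableau} of shape $\lambda$ is a numbering of the $N$ cells of the diagram $\lambda$ by $1,\ldots,N$ that increases along rows and columns. Let $T=(t_{i,j})$ be a uniform random tableau of $n\times n$ square shape. Pittel and Romik \cite[Theorem 1]{PR} found an explicit function $L$ on $[0,1]^2$, recalled in section 5, for which the errors
$$ e_{i,j}=\left|\frac{t_{i,j}}{n^2}-L\left(\frac in,\frac jn\right)\right| $$
tend to $0$ uniformly, in probability. They also proved that with high probability $e_{i,j}\le n^{-(1-\epsilon)/2}$ for all cells with $\min(ij,(n-i)(n-j))>n^{3/2+\epsilon}$. Our first theorem gives a rate at every cell, and identifies the true rate both on the whole square and in its interior.

\paragraph{Theorem 1.} For a cell $(i,j)$, let $p=n-|i-j|$ and $m=\min(i,j,n+1-i,n+1-j)$.

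(i) \emph{A bound at every cell:} for each $\epsilon>0$ there is $C_\epsilon$ such that, for every $n$, with probability at least $1-\epsilon$,
$$ e_{i,j}\le C_\epsilon\,\frac{\log(2p)}{n^{1/2}\,p^{1/6}\,m^{1/3}}\qquad\text{for all }1\le i,j\le n. $$

(ii) \emph{The rate on the whole square:} for each $\epsilon>0$ there is $C_\epsilon$ such that, for large $n$,
$$ \pr\Big(C_\epsilon^{-1}n^{-1/2}\le \max_{i,j}e_{i,j}\le C_\epsilon n^{-1/2}\Big)\ge1-\epsilon. $$

(iii) \emph{The rate in the interior:} if ${\cal K}\subset(0,1)^2$ is the closure of a nonempty open set, then, in probability,
$$ \frac{n}{\log n}\max_{(i/n,j/n)\in{\cal K}}e_{i,j}\ \xrightarrow[n\to\infty]{}\ \max_{(x,y)\in{\cal K}}\frac{2\sqrt2\,L(1-L)}{\sqrt{4L(1-L)-(x-y)^2}},\qquad L=L(x,y). $$

\medskip
In the region considered by Pittel and Romik we have $p\ge m\ge n^{1/2+\epsilon}$, so (i) gives $e_{i,j}=o(n^{-3/4})$ throughout that region. On the sides of the square, away from the corners, it gives $n^{-2/3}\log n$. The fluctuations of a single entry there have order $n^{-2/3}$ \cite{Marchal}.

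\subsection{Tableaux of arbitrary shape}

Now let $\lambda$ be any diagram with $N\ge1$ cells. Let $d$ be the side of its \emph{Durfee square}, that is, the number of cells on its main diagonal. For a general shape the limit surface can be discontinuous \cite{BBFM}, and the right object to study is its inverse. The \emph{content} of the cell $(i,j)$ is $j-i$, and the \emph{height function} of a tableau $T$ is
$$ H_T(x,k)=\#\{(i,j)\in\lambda:\ j-i=x,\ t_{i,j}\le k\}. $$
Let $x_a$ run over the contents of the cells that can be added to $\lambda$, and $y_b$ over those of the cells that can be removed. Put $F_\lambda(z)=\prod_a(z-x_a)/\prod_b(z-y_b)$. For $x\in\R$ and $0<t<1$, the equation
\begin{equation}\label{crit}
\zeta-(1-t)F_\lambda(\zeta)=x
\end{equation}
has at most one root $\zeta(x,t)$ in the upper half-plane $\HH$. Set $\zeta(x,t)=0$ if there is none, and define
\begin{equation}\label{hdef}
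h(x,t)=\frac1\pi\int_0^t\frac{\im\zeta(x,u)}{1-u}\,du .
\end{equation}
This is Biane's limit shape \cite{Biane}, in the form found by Borga, Boutillier, F\'eray and M\'eliot \cite{BBFM}. We apply the formula to $\lambda$ itself, without rescaling. Let
$$ \dev(T)=\max_{x\in\Z,\ 0\le k\le N}|H_T(x,k)-h(x,k/N)|. $$
Our main result is the following.

\paragraph{Theorem 2.} Let $T$ be a uniform random tableau of shape $\lambda$. For every $\epsilon>0$,
$$ \max_{|\lambda|=N}\ \pr\left(\Big|\dev(T)-\frac{\sqrt2}{\pi}\log d\Big|>\epsilon\log d+2\log\log N\right)\xrightarrow[N\to\infty]{}0. $$

\medskip
Thus $\dev(T)/\log d\to\sqrt2/\pi$ in probability along any sequence of diagrams with $\log\log N=o(\log d)$. Since $d\le\sqrt N$, we have $\dev(T)\le(1+o(1))(\log N)/(\pi\sqrt2)$ with high probability for all shapes. This bound is attained whenever the rows and columns have length $O(\sqrt N)$. At a single point, the number of cells plays no role at all.

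\paragraph{Theorem 3.} There are absolute constants $c,C>0$ such that for all $\lambda$, $x\in\Z$, $0\le k\le N$ and $u>0$,
$$ \pr\big(|H_T(x,k)-h(x,k/N)|\ge u\big)\le C\exp\left(-\frac{cu^2}{\log (2d)}\right). $$

\subsection{Earlier work and the method}

For shapes with a scaling limit, convergence of the height function follows from \cite{Biane}; see also \cite{Sun,BBFM}. These theorems give an error $o(\sqrt N)$. \'Sniady \cite{Sniady} and Raposo \cite{Raposo} proved Gaussian fluctuations for averages against polynomial test functions, which do not control the uniform distance. For rectangles, Marchal \cite{Marchal} identified each diagonal with a Jacobi ensemble, and found the limit laws of a corner entry and, for squares, of a boundary entry. We use his identification in section 5.

The closest analogue of Theorem 2 that we know is due to Claeys, Fahs, Lambert and Webb \cite{CFLW}. They showed that in one-cut regular unitary ensembles of size $n$, the eigenvalue counting function has maximal deviation $(1/\pi+o(1))\log n$. That corresponds to a single diagonal. The extra factor $\sqrt2$ in Theorem 2 reflects a maximum over a two-dimensional set, as for the discrete Gaussian free field \cite{BDG}.

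We remove the cells of the tableau one at a time, and follow the Cauchy transform of the remaining diagram along the characteristics of a complex Burgers equation. Such an equation for Young diagrams goes back to Kerov \cite{KerovGrowth}. Martingale estimates along characteristics were developed for nonintersecting walks by Huang \cite{Huang} and for Dyson Brownian motion by Huang and Landon \cite{HL}. What allows us to treat every shape is an exact relation, (\ref{qid}) below, between the strength of the noise and the rate at which errors are damped along one characteristic. The lower bound in Theorem 2 is a truncated second moment argument in the style of Kistler \cite{Kistler} and Berestycki \cite{Ber}.

\subsection{Organization of the paper}

Section 2 introduces the Markov chain and its deterministic counterpart. In section 3 we approximate the error by a martingale and prove Theorem 3. Theorem 2 is proved in section 4 and Theorem 1 in section 5. Section 6 lists some open problems. The letters $c,C$ and the notation $O(\cdot)$ refer to absolute constants unless a dependence is indicated.

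\section{A Markov chain of diagrams and its limit}

\subsection{Continuous tableaux}

Let $U_1<\dots<U_N$ be the order statistics of $N$ independent uniform points of $(0,1)$, independent of $T$. Put $\xi_{i,j}=U_{t_{i,j}}$. This is a uniform random increasing filling of $\lambda$ by numbers in $(0,1)$. Write $B(t)=\#\{k:U_k<t\}$ and $H(x,t)=H_T(x,B(t))$. Throughout, the two time variables are related by
$$ t=e^{-s}. $$
Let $\mu_s$ be the diagram of cells with $\xi_{i,j}<t$, and let $\dim\mu$ be the number of tableaux of shape $\mu$. The numbers $-\log U_k$ are the order statistics of independent exponentials. Hence $(\mu_s)_{s\ge0}$ is a Markov chain started at $\lambda$, which removes from $\mu$ its corner of content $y$ at rate
$$ r_y=|\mu|\,\frac{\dim(\mu\setminus y)}{\dim\mu}. $$
We use Kerov's identity \cite{Kerov}, a consequence of the hook formula:
\begin{equation}\label{kerov}
F_\mu(z)=z-\sum_y\frac{r_y}{z-y}.
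\end{equation}

Let $\sigma_\mu(x)$ be the number of cells of $\mu$ of content $x$, interpolated linearly between integers. Then $\rho_\mu(u)=\mathbf 1_{u<0}-\sigma_\mu'(u)$ takes the values $0$ and $1$, and $\int|\sigma_\lambda'|=2d$. For $z\in\HH$ put
$$ S_\mu(z)=\int\frac{\sigma_\mu(u)}{z-u}\,du,\qquad \psi(z)=\int_{-1}^1\frac{1-|u|}{z-u}\,du . $$
A cell of content $y$ contributes $\psi(z-y)$ to $S_\mu(z)$. We have $\psi'(z)=\log(1-z^{-2})$, and $\psi(z)=1/z+O(|z|^{-3})$ for $|z|\ge2$. Adding the cells one at a time gives
\begin{equation}\label{FS}
F_\mu(z)=z\exp S_\mu'(z),\qquad S_\mu'(z)=\int\frac{\sigma_\mu'(u)}{z-u}\,du .
\end{equation}
In particular, $\arg F_\mu$ is the Poisson integral of $\pi\rho_\mu$. We will often use the Schwarz--Pick bound $|F'(z)|\le\im F(z)/\im z$, valid for every holomorphic $F:\HH\to\HH$.

\subsection{The limiting height function}

With the rates $r_y$ of $\lambda$, which sum to $N$, define
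$$ a(\zeta)=\sum_y\frac{r_y}{|\zeta-y|^2},\qquad z_s(\zeta)=\zeta-(1-t)F_\lambda(\zeta),\qquad \Omega_s=\{\zeta\in\HH:(1-t)a(\zeta)<t\}. $$
By (\ref{kerov}),
\begin{equation}\label{im}
\im F_\lambda(\zeta)=(1+a(\zeta))\im\zeta,\qquad \im z_s(\zeta)=(t-(1-t)a(\zeta))\im\zeta .
\end{equation}
The following facts are standard in free probability. We include their short proofs.

\paragraph{Lemma 1.} (i) The map $z_s$ is a conformal bijection from $\Omega_s$ onto $\HH$, and $|z_s'|\le2t$ on $\Omega_s$.

(ii) The function $h(\cdot,t)$ is Lipschitz and compactly supported, and $\hat\rho=\mathbf 1_{u<0}-\partial_uh(u,t)$ lies in $[0,1]$. Put $\hat F_s=tF_\lambda\circ z_s^{-1}$ and $\hat S_s(z)=\int h(u,t)(z-u)^{-1}du$. Then $\arg\hat F_s$ is the Poisson integral of $\pi\hat\rho$, we have $\im\hat F_s(z)\ge\im z$, and
$$ \hat F_s(z)=z\exp\hat S_s'(z),\qquad \partial_s\hat S_s(z)=\hat F_s(z)-z,\qquad \hat S_0=S_\lambda . $$

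(iii) $0\le\partial_th(x,t)\le\pi^{-1}\sqrt{N/(t(1-t))}$.

\paragraph{Proof.} For $\zeta,\tilde\zeta\in\Omega_s$, the difference quotient of $z_s$ is
$$ t-(1-t)\sum_y\frac{r_y}{(\zeta-y)(\tilde\zeta-y)}. $$
By Cauchy--Schwarz, the subtracted term has modulus less than $t$. This gives injectivity and the bound on $z_s'$. By (\ref{im}) the map $z_s:\Omega_s\to\HH$ is proper, so it is onto.

The function $\hat F_s$ maps $\HH$ into $\HH$. Near infinity it is meromorphic, real on the real axis, and equal to $z-tN/z+O(|z|^{-2})$. So its argument is the Poisson integral of some $\pi\hat\rho$ with $0\le\hat\rho\le1$, and
$$ \log\frac{\hat F_s(z)}z=\int\frac{\mathbf 1_{u<0}-\hat\rho(u)}{z-u}\,du . $$
The numerator has compact support and integral zero. Its compactly supported primitive $\tilde h(\cdot,t)$ is nonnegative and has integral $tN$. For the moment define $\hat S_s$ using $\tilde h$. Then $\hat F_s=z\exp\hat S_s'$ and $\hat S_0=S_\lambda$.

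Differentiate $\log\hat F_s(z_s(\zeta))=\log F_\lambda(\zeta)-s$, using $\partial_sz_s=-\hat F_s(z_s)$. This gives $\partial_s\hat S_s'=\hat F_s'-1$, and integrating from infinity gives $\partial_s\hat S_s=\hat F_s-z$. With $\zeta=z_s^{-1}(z)$ we have $\hat F_s(z)-z=F_\lambda(\zeta)-\zeta$. Since $a\le t/(1-t)$ and $a(\im\zeta)^2\le N$,
$$ 0\le\partial_t(-\im\hat S_s(z))=\frac{a(\zeta)\im\zeta}t\le\sqrt{\frac N{t(1-t)}} . $$
Let $z\in\HH$ tend to $x\in\R$. If (\ref{crit}) has a root in $\HH$, the open mapping theorem shows that $\zeta$ tends to it. The root is therefore unique, and $a=t/(1-t)$ there by (\ref{im}). Otherwise $\im\zeta\to0$. Integrating in $t$ and using dominated convergence, we get $\tilde h=h$ and (iii). \qed

By (iii),
\begin{equation}\label{arcsin}
|h(x,t)-h(x,t')|\le\frac2\pi\sqrt N\,\big|\arcsin\sqrt t-\arcsin\sqrt{t'}\big|\le C\sqrt N\frac{|t-t'|}{\sqrt{t(1-t)}}.
\end{equation}
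Jaeschke \cite{Jae} proved that $\sup_{0<t<1}|B(t)-Nt|/\sqrt{Nt(1-t)}$ is asymptotic to $\sqrt{2\log\log N}$ in probability. Let $\dev^*=\sup_{x\in\Z,\,0<t<1}|H(x,t)-h(x,t)|$. Taking $t'=B(t)/N$ in (\ref{arcsin}), we obtain
\begin{equation}\label{depois}
|\dev(T)-\dev^*|\le C\sqrt{\log\log N}
\end{equation}
with probability tending to $1$, uniformly in $\lambda$.

\subsection{Two deterministic estimates}

Write
$$ g_s=\sigma_{\mu_s}-h(\cdot,t),\qquad D_s=S_{\mu_s}-\hat S_s,\qquad R_s(z)=\im z\cdot\sin\arg\hat F_s(z). $$
Thus $g_s(x)=H(x,t)-h(x,t)$ for integer $x$, and $D_s'=\log(F_{\mu_s}/\hat F_s)$. On each vertical line, $R_s$ takes every positive value. Harnack's inequality for $\arg\hat F_s$ and $\pi-\arg\hat F_s$ gives
\begin{equation}\label{harnack}
R_s(z)/10\le R_s(\tilde z)\le10R_s(z)\qquad\text{if }|\tilde z-z|\le\tfrac12\im z .
\end{equation}
The first estimate recovers $g_s$ from $D_s$.

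\paragraph{Lemma 2.} If $z=x_0+i\eta\in\HH$ and $|x-x_0|\le\eta$, then
$$ |\pi g_s(x)+\im D_s(z)|\le C\big(R_s(z)+\eta|D_s'(z)|\big). $$

\paragraph{Proof.} Drop the index $s$, and put $I=\int|g'(x_0+v)|\,\eta^2(v^2+\eta^2)^{-1}dv$. Since $g'=\hat\rho-\rho_\mu$, the function $|g'|$ is bounded both by $\hat\rho+\rho_\mu$ and by $2-\hat\rho-\rho_\mu$. The arguments of $F_\mu(z)$ and $\hat F(z)$ differ by $\im D'(z)$. Hence $I\le\pi R_s(z)+\eta|D'(z)|$. Clearly $|g(x)-g(x_0)|\le2I$. Integration by parts gives
$$ \pi g(x_0)+\im D(z)-\eta\re D'(z)=-\int g'(x_0+v)\left[\arctan\frac\eta v-\frac{\eta v}{v^2+\eta^2}\right]dv . $$
The bracket is $O(\eta^2/(v^2+\eta^2))$, so the right side is $O(I)$. \qed

The second estimate is where the Durfee square enters. Let ${\cal P}$ consist of $0$ and the integers in the support of $\sigma_\lambda'$. It has at most $4d+1$ elements, and by (\ref{FS}) it contains all zeros and poles of $F_\lambda$. Define
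$$ w(\zeta)=\sum_{k\in{\cal P}}\frac{\im\zeta}{|\zeta-k|}\le4d+1 . $$

\paragraph{Lemma 3.} Let $\zeta\in\Omega_s$ and $z=z_s(\zeta)$, and suppose $R_s(z)\ge1$. Then
$$ 0\le\frac{t\im\zeta}{\im z}-1=\frac{(1-t)a(\zeta)\im\zeta}{\im z}\le Cw(\zeta). $$

\paragraph{Proof.} The equality is (\ref{im}). Write $\eta_0=\im\zeta$, and note that $\eta_0\ge\im z\ge1$. On $\Omega_s$ we have $1-t\le1/(1+a)$. Also $\im z\ge1/\sin\arg F_\lambda(\zeta)=|F_\lambda(\zeta)|/((1+a)\eta_0)$. So the quantity in question is at most
$$ \frac{a\eta_0^2}{|F_\lambda(\zeta)|}=\eta_0\frac{\im(F_\lambda(\zeta)-\zeta)}{|F_\lambda(\zeta)|}\le\eta_0\min\big(1,|1-e^{-S_\lambda'(\zeta)}|\big)\le2\eta_0|S_\lambda'(\zeta)| . $$
By (\ref{FS}), the last expression is at most $Cw(\zeta)$. \qed

\section{Fluctuations along a characteristic}

\subsection{A local estimate}

Fix $\zeta\in\HH$. We abbreviate
$$ z=z_s(\zeta),\quad\eta=\im z,\quad\eta_0=\im\zeta,\quad f=\hat F_s(z)=tF_\lambda(\zeta),\quad\theta=\arg F_\lambda(\zeta). $$
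Then $dz/ds=-f$, $d\eta/ds=-|f|\sin\theta$, and $R_s(z)=\eta\sin\theta$. For $1\le R\le\eta_0\sin\theta$, let $s_R=s_R(\zeta)$ be the time at which $\eta\sin\theta=R$. It exists by (\ref{im}). We consider only times $s\le s_R$, so that $\eta\ge R$. Changing variables from $s$ to $\eta$, and using Lemma 3, we find
\begin{equation}\label{ints}
\int_0^{s_R}\frac{|f|}{\eta^2}\,ds\le\frac1R,\qquad \int_0^s\Big(\frac{\im f}\eta-1\Big)ds=\log\frac{t\eta_0}\eta\le\log(Cd).
\end{equation}
Since $\partial_s\log z_s'(\zeta)=-\hat F_s'(z)$, we also have
\begin{equation}\label{v}
v_s=v_s(\zeta):=\frac12\log\frac{\eta_0|z_s'(\zeta)|}\eta=\frac12\int_0^s\Big(\frac{\im f}\eta-\re\hat F_s'(z)\Big)ds .
\end{equation}
The function $v_s$ is nondecreasing by Schwarz--Pick. By Lemmas 1(i) and 3, $v_s\le\frac12\log(Cd)$.

Turning to the random quantities, write $F=F_{\mu_s}(z)$ and $F'=F_{\mu_s}'(z)$, and let $r_y$ now denote the rates of $\mu_s$. Put
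$$ \Delta=D_s'(z)=\log(F/f),\qquad X_s=\eta\Delta . $$
From (\ref{kerov}) we get $\sum_yr_y|z-y|^{-2}=\im F/\eta-1$, and the basic identity
\begin{equation}\label{qid}
q:=\sum_yr_y\Big(\im\frac1{z-y}\Big)^2=\sum_y\frac{r_y\eta^2}{|z-y|^4}=\frac12\Big(\frac{\im F}\eta-\re F'\Big).
\end{equation}
By the \emph{drift} of a process we mean its derivative between jumps, plus the sum of its possible jumps multiplied by their rates. A process minus the integral of its drift is a martingale. There is no issue of integrability, as the chain has finitely many states.

\paragraph{Lemma 4.} There is an absolute constant $C_0\ge2$ such that, if $K\ge1$ and $C_0K\le R\le\eta_0\sin\theta$, then
$$ \pr\Big(\sup_{s\le s_R}|X_s|>K\Big)\le C\log(2d)\,e^{-K^2/10}. $$

\paragraph{Proof.} Let $\tau_0=\inf\{s:|X_s|>K\}$. Before $\tau_0$ we have $|\Delta|\le1/2$, and so
\begin{equation}\label{before}
|F-f|\le\frac{2K|f|}\eta,\qquad |F'|\le\frac{C|f|}\eta,\qquad \sum_y\frac{r_y}{|z-y|^3}\le\frac{C|f|}{\eta^2}.
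\end{equation}
Between jumps, $d\Delta/ds=1-F'e^{-\Delta}$. Removing the corner $y$ changes $\Delta$ by $-\psi'(z-y)$, and
$$ -\sum_yr_y\psi'(z-y)=F'-1+O(|f|\eta^{-3}). $$
So the drift of $X$ is
$$ -\frac{\im f}\eta X+\eta F'(1-e^{-\Delta})+O\Big(\frac{|f|}{\eta^2}\Big)=\Big(F'-\frac{\im F}\eta\Big)X+O\Big(\frac{K^2|f|}{\eta^2}\Big). $$
By (\ref{qid}), the coefficient of $X$ has real part $-2q$. The jumps $J_y=-\eta\psi'(z-y)$ of $X$ satisfy $|J_y|\le\frac43\eta|z-y|^{-2}$. Therefore $\sum_yr_y|J_y|^2\le2q$ and $K|J_y|\le4/(3C_0)$.

Consider $\Phi=\exp(|X|^2/8)$. A jump multiplies $\Phi$ by $e^{u_y}$, where $u_y=(2\re(\overline XJ_y)+|J_y|^2)/8$. Using $e^u\le1+u+u^2$ for $|u|\le1$, we get
$$ \sum_yr_y\Big(e^{u_y}-1-\tfrac14\re(\overline XJ_y)\Big)\le\sum_yr_y|J_y|^2\Big(\frac14+\frac{|X|^2}8\Big)\le q\Big(\frac12+\frac{|X|^2}4\Big). $$
Hence the drift of $\Phi$ is at most
$$ \Phi\left(q\,\frac{2-|X|^2}4+\frac{CK^3|f|}{\eta^2}\right)\le q+\frac{CK^3|f|}{\eta^2}\,\Phi . $$
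It follows that $\Phi\exp(-CK^3\int_0^s|f|\eta^{-2})-\int_0^sq$, stopped at $\tau_0\wedge s_R$, is a supermartingale started at $1$. Also $q\le\im F/\eta-1$, so (\ref{ints}) and (\ref{before}) give $\int_0^{\tau_0\wedge s_R}q\le C\log(2d)$. Thus
$$ \pr(\tau_0\le s_R)\exp(K^2/8-CK^3/R)\le C\log(2d). $$
Choose $C_0$ so large that $CK/R\le1/40$. \qed

\subsection{The martingale}

Put $j_y=\im\psi(z-y)$, so that $|j_y|\le1/\eta$. Let $M_s=M_s(\zeta)$ be the martingale started at $0$ that jumps by $j_y$ when the corner $y$ is removed, and has derivative $-\sum_yr_yj_y$ between jumps. Its predictable variation is $\langle M\rangle_s=\int_0^s\sum_yr_yj_y^2$.

\paragraph{Lemma 5.} Let $K\ge1$ and $10C_0K\le R\le\eta_0\sin\theta$. There is a stopping time $\tau=\tau(\zeta)$, with values in $[0,s_R]\cup\{\infty\}$, such that
$$ \pr(\tau<\infty)\le C\log^2(2d)\,e^{-K^2/10}, $$
and such that for $s\le s_R$ with $s<\tau$ we have (\ref{before}) and

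(i) $\pi g_s(x)=M_s+O(\eta\sin\theta)$ whenever $|x-\re z|\le\eta$;

(ii) $\langle M\rangle_s=v_s+O(1)$.

\paragraph{Proof.} Let $\beta_s$ be the fraction of the circle $|\tilde z-z|=\eta/2$ on which $\im\tilde z\cdot|D_s'(\tilde z)|>K$. Each point of this circle lies on a characteristic, and $R_s(\tilde z)\ge C_0K$ by (\ref{harnack}). So Lemma 4 gives $\E\beta_s\le C\log(2d)e^{-K^2/10}$. Let $\tau$ be the first time, up to $s_R$, at which $\tau_0$ is reached or $\int_0^s\beta_s(\im f/\eta-1)\,ds$ reaches $1$. The bound on $\pr(\tau<\infty)$ follows from Lemma 4, (\ref{ints}) and Markov's inequality.

By Lemma 1(ii), the derivative of $D_s(z_s)$ between jumps is $z-f-f\Delta$. Its jumps are $-\psi(z-y)$, and $-\sum_yr_y\psi(z-y)=F-z+O(|f|\eta^{-2})$. Its drift is therefore
$$ f(e^\Delta-1-\Delta)+O(|f|\eta^{-2})=O(K^2|f|\eta^{-2}). $$
Hence $-\im D_s(z)=M_s+O(K^2/R)$. Since $K\le R\le\eta\sin\theta$, Lemma 2 gives (i).

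We have $\sum_yr_yj_y^2=q+O(|f|\eta^{-2})$. In view of (\ref{ints})--(\ref{before}), part (ii) reduces to showing that $\int_0^s|F'-\hat F_s'(z)|\,ds=O(1)$. On the circle, $|\hat F_s|\le C|f|$ by Schwarz--Pick. So $|F_{\mu_s}-\hat F_s|\le CK|f|/\eta$ outside the exceptional fraction $\beta_s$. Harnack's inequality applies to the nonnegative harmonic functions $\im(F_{\mu_s}(\tilde z)-\tilde z)$ and $\im(\hat F_s(\tilde z)-\tilde z)$. It shows that on the whole circle
$$ |\im(F_{\mu_s}-\hat F_s)|\le6(\im f-\eta)+CK|f|/\eta . $$
The derivative of a holomorphic function at the center is at most $C/\eta$ times the average modulus of its imaginary part on the circle. Thus
$$ |F'-\hat F_s'(z)|\le CK|f|\eta^{-2}+C\beta_s(\im f/\eta-1), $$
and the integral of the right side up to $\tau$ is $O(1)$. \qed

From now on $M$ is stopped at $\tau\wedge s_R$. For a bounded predictable process $\gamma_s$ that vanishes after $\tau\wedge s_R$, the process
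\begin{equation}\label{W}
W_s=\exp\left(\int_0^s\gamma\,dM-\int_0^s\sum_yr_y\big(e^{\gamma j_y}-1-\gamma j_y\big)\right)
\end{equation}
is a martingale of mean $1$. If $|\gamma|\le R$, the second integral is at most $\int_0^s\gamma^2d\langle M\rangle$. If $|\gamma|\le6$, then (\ref{ints}) and (\ref{before}) give the more precise formula
\begin{equation}\label{logW}
\log W_s=\int_0^s\gamma\,dM-\frac12\int_0^s\gamma^2\,d\langle M\rangle+O(1).
\end{equation}

\subsection{Proof of Theorem 3}

We first prove the version for continuous tableaux:
\begin{equation}\label{tail}
\pr(|H(x,t)-h(x,t)|\ge u)\le C\exp(-cu^2/\log(2d)).
\end{equation}
We may assume that $u^2/\log(2d)$ exceeds a large absolute constant. Put $K=c_1u$ and $R=10C_0K$. Choose $z$ with $\re z=x$ and $R_s(z)=R$, and let $\zeta=z_s^{-1}(z)$, so that $s=s_R(\zeta)$. If $c_1$ is small, Lemma 5(i) shows that the event in (\ref{tail}) forces $\tau<\infty$ or $|M_s|\ge u$.

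The first possibility has probability at most $Ce^{-cu^2}$. For the second, note that $\langle M\rangle_s\le C\log(2d)$. Apply Markov's inequality to (\ref{W}) with $\gamma=\pm c_2u/\log(2d)$, where $c_2$ is small. This proves (\ref{tail}).

Now choose $t$ with $\arcsin\sqrt t=\arcsin\sqrt{k/N}+u/(2\sqrt N)$, or $t=1$ if this is impossible. By (\ref{arcsin}), $h(x,t)\le h(x,k/N)+u/2$. Moreover $H_T(x,k)\le H(x,t)$ unless $B(t)<k$, which can happen only if $t<1$. The relative entropy between the Bernoulli laws with parameters $k/N$ and $t$ is at least their squared Hellinger distance $2-2\cos(u/(2\sqrt N))$. So Chernoff's bound gives $\pr(B(t)<k)\le e^{-cu^2}$. With (\ref{tail}), this bounds the upper tail. The lower tail is treated in the same way. \qed

\section{The largest deviation}

In this section $\ell$ is a parameter tending to infinity, with $\log d\le2\ell$. We apply Lemma 5 with
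$$ K=\ell^{2/3},\qquad R=\ell^{3/4}. $$
Then $K/R\to0$, $R=o(\ell)$, and $\pr(\tau<\infty)\le\exp(-c\ell^{4/3})$ for large $\ell$.

\subsection{The upper bound}

\paragraph{Lemma 6.} Let $\ell=\log d+\log\log N$ and $\epsilon>0$. Then $\pr(\pi\dev^*>(\sqrt2+\epsilon)\ell)\to0$ as $N\to\infty$, uniformly in $\lambda$.

\paragraph{Proof.} Call $\zeta$ \emph{bad} if $\eta_0\sin\theta\ge R$ and either $\tau(\zeta)<\infty$ or $\sup_s|M_s(\zeta)|>(\sqrt2+\epsilon/2)\ell$. We have $\langle M\rangle\le\ell/2+C$. By (\ref{logW}) with $\gamma=\pm2\sqrt2$ and Doob's inequality, for large $N$ each $\zeta$ is bad with probability at most $Ce^{-(2+\epsilon)\ell}$.

Let $\nu$ be the measure with density $(w(\zeta)/\im\zeta)^2$ on the strip $1\le\im\zeta\le N^5$. By Cauchy--Schwarz, its total mass is at most
$$ |{\cal P}|\sum_{k\in{\cal P}}\int_1^{N^5}\!\!\int_\R\frac{dx\,dy}{(x-k)^2+y^2}\le Cd^2\log N\le Ce^{2\ell}. $$
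So the $\nu$-measure of the bad set tends to $0$ in probability. We will show that a single large value of $|g_s|$ makes it at least an absolute constant.

Times $t<N^{-2}$ can be ignored. Indeed, for them $h\le1$ by (\ref{arcsin}), and $H=0$ except with probability $1/N$. So let $t\ge N^{-2}$, and suppose that $\pi\max_{x\in\R}|g_s(x)|>(\sqrt2+\epsilon)\ell$.

Call a real point \emph{frozen} if $\hat F_s$ extends analytically across it with real nonzero values on the axis. The frozen points form an open set with compact nonempty complement. On each of its components $\hat\rho$ is identically $0$ or identically $1$, so $g_s'=\hat\rho-\rho_{\mu_s}$ has constant sign there. Hence $|g_s|$ attains its maximum at a point $x$ that is not frozen. Choose $z=x+i\eta$ with $R_s(z)=10R$, and put $\zeta=z_s^{-1}(z)$.

We claim that $w(\zeta)\ge c_0$ for an absolute constant $c_0>0$. Suppose that $w(\zeta)<c_0$, with $c_0$ small. Then ${\cal P}$ is at distance at least $\eta_0/c_0$ from $\zeta$, and Lemma 3 gives $(1-t)a(\zeta)\le Cc_0t$. So on the disc of radius $3\eta_0$ about $\zeta$, the function $F_\lambda$ has no zeros or poles, and $|z_s'-t|\le2(1-t)a(\zeta)\le t/10$. In particular $|z_s(\re\zeta)-x|\le1.1\,t\eta_0$. Therefore $x=z_s(\zeta_1)$ for a real $\zeta_1$ with $|\zeta_1-\re\zeta|<2\eta_0$. The local inverse of $z_s$ near $\zeta_1$ extends $z_s^{-1}$ across $x$ and shows that $x$ is frozen. This contradiction proves the claim.

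The claim gives $|\zeta|\le CN\eta_0$. Hence $|F_\lambda(\zeta)|\le CN\eta_0$ and $\sin\theta\ge c/N$. Lemma 3 gives $\eta\ge c\eta_0N^{-3}$. As $\eta\sin\theta=10R$, we conclude that $10R\le\eta_0\le N^5/2$ for large $N$.

Let ${\cal D}$ be the disc about $\zeta$ of radius $\eta/(8t)$, which is at most $\eta_0/8$. It lies in the strip, and $w\ge w(\zeta)/2$ on it. By Lemma 3 and the claim,
$$ \nu({\cal D})\ge c\Big(\frac{w(\zeta)\,\eta}{t\eta_0}\Big)^2\ge c\Big(\frac{w(\zeta)}{1+Cw(\zeta)}\Big)^2\ge c'>0 . $$
Following radii of ${\cal D}$ and using Lemma 1(i), we see that ${\cal D}\subset\Omega_s$, and that each $\tilde z\in z_s({\cal D})$ satisfies $|\tilde z-z|\le\eta/4$. Thus $|x-\re\tilde z|\le\im\tilde z$, and $R\le R_s(\tilde z)\le100R$ by (\ref{harnack}). If some point of ${\cal D}$ were not bad, Lemma 5(i) would give $\pi|g_s(x)|\le(\sqrt2+\epsilon/2)\ell+O(R)$, which is false for large $N$. So all of ${\cal D}$ is bad. \qed

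\subsection{A second moment argument}

\paragraph{Lemma 7.} Fix $\epsilon>0$ and $0<\varrho\le1/2$. Consider a sequence of diagrams, of parameters $\ell\to\infty$ as above, and of discs ${\cal D}=\{\zeta:|\zeta-\zeta_*|\le\varrho\im\zeta_*\}$ with $\zeta_*\in\HH$. Suppose that, uniformly on ${\cal D}$,
$$ \eta_0\sin\theta\ge R,\qquad v_{s_R}(\zeta)\ge(1/2-o(1))\ell . $$
Then, with probability tending to $1$, there are $\zeta\in{\cal D}$ and $x\in\Z$ such that, at time $s=s_R(\zeta)$,
$$ |x-\re z_s(\zeta)|\le1,\qquad \pi g_s(x)\ge(\sqrt2-\epsilon)\ell . $$

\paragraph{Proof.} Fix $0<\gamma<2\sqrt2$ and $0<\delta<1/4$, and then $\delta'>0$ with $6\delta'<\delta(2-\gamma^2/4)$. Constants may depend on these numbers and on $\varrho$. For $\zeta\in{\cal D}$, let $s_*$ be the first time at which $v_s=\delta\ell$. Let $W=W(\zeta)$ be the martingale (\ref{W}) with $\gamma_s=\gamma\mathbf 1\{s_*<s\le\tau\wedge s_R\}$. Define the event
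$$ {\cal E}={\cal E}(\zeta)=\big\{\tau=\infty,\ \ |M_s-\gamma(v_s-\delta\ell)_+|\le\delta'\ell\ \text{ for all }s\le s_R\big\}. $$
Let $Z$ be the average of $W_\infty(\zeta)\mathbf 1_{{\cal E}(\zeta)}$ over $\zeta\in{\cal D}$. We will show that $\E Z\to1$ and $\limsup\E Z^2\le1$, so that $\pr(Z>0)\to1$. This suffices. Indeed, on ${\cal E}$ we have $M_{s_R}\ge(\gamma/2-\gamma\delta-\delta'-o(1))\ell$. We can then apply Lemma 5(i), having chosen $\gamma$ close to $2\sqrt2$ and $\delta$ small.

\emph{The first moment.} Under the probability $\mathbb Q$ with density $W_\infty$, the jump rates are $r_ye^{\gamma_sj_y}$. So $M$ acquires the drift $\sum_yr_yj_y(e^{\gamma_sj_y}-1)$. By (\ref{ints}), (\ref{before}) and Lemma 5(ii), the integral of this drift up to time $s\le\tau\wedge s_R$ is $\gamma(v_s-\delta\ell)_++O(1)$. The remaining $\mathbb Q$-martingale has variance $O(\ell)$. By Doob's inequality, it exceeds $\delta'\ell/2$ in modulus with $\mathbb Q$-probability $O(1/\ell)$. Next, (\ref{logW}) for $\gamma$ and $2\gamma$ gives $\E W_\infty^2\le e^{C\ell}$. Hence
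$$ \mathbb Q(\tau<\infty)\le\big(e^{C\ell}\,\pr(\tau<\infty)\big)^{1/2}\to0 . $$
So $\mathbb Q({\cal E})\to1$ uniformly on ${\cal D}$, and $\E Z\to1$.

\emph{Two characteristics.} Let $\tilde\zeta\ne\zeta$ be a second point of ${\cal D}$, and mark all its quantities with a tilde. For $s\le s_R\wedge\tilde s_R$ put
$$ G_s=\log\frac{|z-\overline{\tilde z}|}{|z-\tilde z|}>0 . $$
This is nonincreasing in $s$, by Schwarz--Pick applied to $z_s\circ z_{s'}^{-1}$ for $s<s'$. The product $W\tilde W$ has drift $\Lambda W\tilde W$, where $\Lambda=\sum_yr_y(e^{\gamma_sj_y}-1)(e^{\tilde\gamma_s\tilde\jmath_y}-1)$. This vanishes unless $\gamma_s=\tilde\gamma_s=\gamma$. In that case, (\ref{before}) and (\ref{kerov}) give, up to an error $O(|f|\eta^{-2}+|\tilde f|\tilde\eta^{-2})$,
$$ \Lambda=\gamma^2\sum_yr_y\im\frac1{z-y}\im\frac1{\tilde z-y}=\frac{\gamma^2}2\re\left[\frac{F-\overline{\tilde F}}{z-\overline{\tilde z}}-\frac{F-\tilde F}{z-\tilde z}\right]. $$
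If we replace $F,\tilde F$ by $f,\tilde f$, the right side becomes $-(\gamma^2/2)\,dG_s/ds$. When $G_s\le1$ we have $|z-\tilde z|\ge(\eta+\tilde\eta)/e$, so the replacement costs $O(K|f|\eta^{-2}+K|\tilde f|\tilde\eta^{-2})$. By (\ref{ints}), all these errors integrate to $O(K/R)=o(1)$. Let ${\cal F}_s$ be the filtration of the chain. We conclude that, for a deterministic time $s$ with $G_s\le1$,
\begin{equation}\label{pair}
\E(W_\infty\tilde W_\infty\mid{\cal F}_s)\le\exp(\gamma^2G_s/2+o(1))\,W_s\tilde W_s .
\end{equation}
If $s\ge s_R\wedge\tilde s_R$, one of the martingales has stopped, and (\ref{pair}) holds with the exponential replaced by $1$.

To estimate $G_s$, transfer the univalent function $z_s^{-1}$ to the unit disc by $u=(\tilde z-z)/(\tilde z-\overline z)$, for which $|u|=e^{-G_s}$. Koebe's growth theorem gives
$$ |\zeta-\tilde\zeta|\le\frac{2\eta}{|z_s'(\zeta)|}\cdot\frac{|u|}{(1-|u|)^2}\le\frac{2\eta_0e^{-2v_s}}{G_s^2}. $$
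With $\kappa=|\zeta-\tilde\zeta|/\eta_0$, this reads
\begin{equation}\label{koebe}
G_s^2\le2e^{-2v_s}/\kappa .
\end{equation}

\emph{The second moment.} If $\kappa\ge e^{-\delta\ell}$, apply (\ref{pair}) at $s=s_*$. There $W_s=1$, and (\ref{koebe}) gives $G_s=o(1)$ unless $\tilde W$ has already stopped. Since $\E\tilde W_s=1$, we get $\E W_\infty\tilde W_\infty\le1+o(1)$.

If $\kappa<e^{-\delta\ell}$, let $s$ be the first time at which $e^{2v_s}=2/\kappa$, or $s=s_R$ if there is none. By (\ref{koebe}), inequality (\ref{pair}) holds at this time with a bounded factor. On ${\cal E}$, (\ref{logW}) and Lemma 5(ii) give
$$ W_s\le C\exp(\gamma^2v_s/2+6\delta'\ell)\le C'\kappa^{-\gamma^2/4}e^{6\delta'\ell}=:b . $$
The event $\{W_s\le b\}$ belongs to ${\cal F}_s$. Therefore
$$ \E(W_\infty\tilde W_\infty\mathbf 1_{\cal E})\le C\,\E(\mathbf 1\{W_s\le b\}W_s\tilde W_s)\le Cb . $$
Since $\gamma^2/4<2$, integration over these pairs shows that they contribute to $\E Z^2$ at most
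$$ C\exp\big(6\delta'\ell-\delta\ell(2-\gamma^2/4)\big)=o(1). $$
Thus $\limsup\E Z^2\le1$. \qed

To check the hypothesis of Lemma 7, we use the following bound, in which the $r_y$ are the rates of $\lambda$. If $\eta_0\sin\theta\ge2R$, then
\begin{equation}\label{vlow}
e^{2v_{s_R}(\zeta)}\ge\frac1{R\,|F_\lambda(\zeta)|}\sum_y\frac{r_y\,\eta_0^4}{|\zeta-y|^4}.
\end{equation}
Indeed, at time $s_R$ we have $\eta=R/\sin\theta\le\eta_0/2$. So (\ref{im}) gives $1-t\ge1/(2(1+a))$, and
$$ \re z_s'(\zeta)=\frac\eta{\eta_0}+2(1-t)\sum_y\frac{r_y\eta_0^2}{|\zeta-y|^4}\ge\frac1{1+a}\sum_y\frac{r_y\eta_0^2}{|\zeta-y|^4}. $$
Multiplying by $\eta_0/\eta=(1+a)\eta_0^2/(R|F_\lambda(\zeta)|)$ gives (\ref{vlow}).

\subsection{Proof of Theorem 2}

It suffices to consider an arbitrary sequence of diagrams with $N\to\infty$. The upper bound on $\dev(T)$ follows from Lemma 6 and (\ref{depois}). The lower bound is vacuous when $\log d\le4\log\log N$, because $4\sqrt2/\pi<2$. So assume the opposite, and put
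$$ \ell=\log d-2\log\log N\ge\tfrac12\log d . $$

We must find a suitable disc. Since $\sigma_\lambda(u)\ge d-|u|$, we have $-\im S_\lambda(id)\ge cd$. On the other hand, by (\ref{FS}) and (\ref{kerov}),
$$ -\im S_\lambda(id)=\int_d^\infty\log\frac{|F_\lambda(i\eta)|}\eta\,d\eta\le\sum_yr_y\int_d^\infty\frac{d\eta}{\eta|i\eta-y|}\le\sum_y\frac{r_y(1+\log N)}{\max(d,|y|)} . $$
Split the last sum into $O(\log N)$ parts according to the dyadic size of $\max(d,|y|)$. We find $Y\ge d$ with
$$ \frac1Y\sum_{|y|\le Y}r_y\ge\frac{cd}{\log^2N}=ce^\ell . $$

Let ${\cal D}=\{\zeta:|\zeta-iY|\le Y/2\}$. On this disc $|S_\lambda'|\le2d/\eta_0\le4$, so $|F_\lambda|\le CY$. It follows that $\eta_0\sin\theta\ge\eta_0^2/|F_\lambda|\ge cd\ge2R$ for large $N$. Keeping only the terms with $|y|\le Y$ in (\ref{vlow}), we get $e^{2v_{s_R}}\ge ce^\ell/R$. So Lemma 7 applies, and $\pi\dev^*\ge(\sqrt2-\epsilon)\ell$ with probability tending to $1$. Together with (\ref{depois}), this is the required lower bound. \qed

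\section{The square}

\subsection{The diagonals}

Let $\lambda$ be the $n\times n$ square, so that $F_\lambda(\zeta)=\zeta-n^2/\zeta$. By transposition it is enough to consider a diagonal of content $0\le x<n$. It has $p=n-x$ cells. Put $\beta=\sqrt{1-x^2/n^2}$, and note that $\beta^2\ge p/n$. Solving (\ref{crit}), we find
\begin{equation}\label{dens}
\partial_th(x,t)=\frac{\sqrt{(4t(1-t)n^2-x^2)_+}}{2\pi t(1-t)}=\frac{2n}\pi\,\frac{\sqrt{(\beta^2-\omega^2)_+}}{1-\omega^2},\qquad\omega=1-2t .
\end{equation}
Thus $h(x,\cdot)$ is an increasing bijection from $[\frac{1-\beta}2,\frac{1+\beta}2]$ onto $[0,p]$. Call its inverse $Q$.

Pittel and Romik define $L$ by its level curves $v=\tilde g_\alpha(u)$, in axes rotated by $45$ degrees. These satisfy $\tilde g_0(u)=|u|$ and $\partial_\alpha\tilde g_\alpha(u)=\sqrt{(2\alpha(1-\alpha)-u^2)_+}/(\pi\alpha(1-\alpha))$; see \cite[section 3.4]{PR}. Comparing with (\ref{dens}), we get $h(x,\alpha)=n(\tilde g_\alpha(u)-|u|)/\sqrt2$ for $u=x/(n\sqrt2)$. Hence
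$$ L\Big(\frac kn,\frac{k+x}n\Big)=Q(k),\qquad1\le k\le p . $$

Write $\xi_k=\xi_{k,k+x}$. Marchal \cite[Theorems 3 and 4]{Marchal} proved that $\xi_1<\dots<\xi_p$ have joint density proportional to
\begin{equation}\label{jacobi}
\prod_{k<l}(\xi_l-\xi_k)^2\prod_k\xi_k^x(1-\xi_k)^x ,
\end{equation}
and that the same holds for the diagonal of content $x$ in the rectangle with $p$ rows and $p+2x$ columns. For that rectangle $F(\zeta)=\zeta-(n^2-x^2)/(\zeta-2x)$, and solving (\ref{crit}) gives (\ref{dens}) again. But its Durfee square has side $p$. Applying (\ref{tail}) to the rectangle, we therefore obtain for the square
\begin{equation}\label{tailp}
\pr(|H(x,t)-h(x,t)|\ge u)\le C\exp(-cu^2/\log(2p)).
\end{equation}

\paragraph{Lemma 8.} Let $u\ge1$, $1\le k\le p$ and $m=\min(k,p+1-k)$. If $y\in[0,p]$ and $|y-k|\le u$, then
$$ |Q(y)-Q(k)|\le Cu\,(n^2\beta m)^{-1/3}. $$

\paragraph{Proof.} Let $0\le\omega<\beta$. The ratio $(\beta^2-\omega^2)/(1-\omega^2)$ decreases in $\omega$, so (\ref{dens}) gives
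$$ h\le\frac n\pi\sqrt{\frac{\beta^2-\omega^2}{1-\omega^2}}\int_\omega^\beta\frac{dv}{\sqrt{1-v}}\le\frac{Cn\sqrt{\beta^2-\omega^2}\,(\beta-\omega)}{1-\omega^2}\le\frac{C(\partial_th)^3}{n^2\beta}. $$
By this and the symmetry $t\leftrightarrow1-t$, we have $Q'(y)\le C(n^2\beta\min(y,p-y))^{-1/3}$. If $m\ge4u$, then $\min(y,p-y)\ge m/2$ on the range of integration, and the lemma follows. If $m<4u$, integration gives the bound $Cu^{2/3}(n^2\beta)^{-1/3}$, which is again sufficient. \qed

A bound on the height function does not prevent a few entries from lying far outside the range of $Q$. The next lemma does.

\paragraph{Lemma 9.} Let $u\ge1$ and $\delta=u^{2/3}(n^2\beta)^{-1/3}$. Each of the events $\{\xi_1<Q(0)-2\delta\}$ and $\{\xi_p>Q(p)+2\delta\}$ has probability at most $pe^{-8u}$.

\paragraph{Proof.} By symmetry we treat the first event. We may assume $Q(0)>2\delta$, and then $x\ge1$. Write $1-2t=\cos\phi$. Let $f_k(\phi)$, $0\le k<p$, be the functions $(\sin\phi)^{x+1/2}P_k^{(x,x)}(\cos\phi)$, normalized in $L^2(0,\pi)$, where $P_k^{(x,x)}$ is the Jacobi polynomial. In the variable $\phi$, the orthogonal polynomial ensemble (\ref{jacobi}) has intensity $\sum_kf_k^2$. By \cite[(4.24.2)]{Szego},
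$$ f_k''=V_kf_k,\qquad V_k(\phi)=\frac{x^2-1/4}{\sin^2\phi}-(k+x+\tfrac12)^2 . $$
Let $\phi_1$ and $\phi_2$ correspond to $t=Q(0)-\delta$ and $t=Q(0)-2\delta$. Then $\phi_1-\phi_2\ge2\delta$ and $\cos\phi_1=\beta+2\delta$. Also $\sin^2\phi_1\ge2\delta\ge2/n$. Since $k+x+\frac12\le n-\frac12$, for $\phi\le\phi_1$ we have
$$ V_k(\phi)\ge\frac{x^2}{\sin^2\phi_1}-n^2=\frac{n^2(\cos^2\phi_1-\beta^2)}{\sin^2\phi_1}\ge4n^2\beta\delta=:\kappa^2 . $$
Now $f_k(0)=f_k'(0)=0$ and $f_k>0$ near $0$. So $f_k$ is convex and positive on $(0,\phi_1]$. The function $e^{\kappa\phi}(f_k'-\kappa f_k)$ is then nondecreasing, whence $f_k'\ge\kappa f_k$. Therefore
$$ \int_0^{\phi_2}f_k^2\le e^{-2\kappa(\phi_1-\phi_2)}\le e^{-4\kappa\delta}=e^{-8u}. $$
Summing over $k$ bounds the expected number of points below $Q(0)-2\delta$. \qed

\subsection{Proof of Theorem 1}

By the Dvoretzky--Kiefer--Wolfowitz inequality, $n\max_k|U_k-k/n^2|$ is bounded in probability, uniformly in $n$. An error of order $1/n$ is harmless in all three parts. So we may replace $t_{i,j}/n^2$ by $\xi_{i,j}$.

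(i) On a diagonal of length $p$, put $u=A\log(2p)$ with $A$ large. If $k-u>0$, then $\xi_k<Q(k-u)$ implies $H(x,t)-h(x,t)\ge u$ at $t=Q(k-u)$. If $k+u<p$, then $\xi_k>Q(k+u)$ implies $H(x,t)-h(x,t)\le-u$ at $t=Q(k+u)$. By (\ref{tailp}) and Lemma 9, the probability that any of these events, or of the events in Lemma 9, occurs on any diagonal is at most
$$ C\sum_{p\ge1}p\left((2p)^{-cA^2}+(2p)^{-8A}\right). $$
This is less than $\epsilon/2$ for large $A$. Suppose that none of them occurs. For $k\le u$ we bound $\xi_k$ below by $Q(0)-2\delta$, and for $k\ge p-u$ we bound it above by $Q(p)+2\delta$. In these two cases $m\le2u$, so $\delta\le Cu(n^2\beta m)^{-1/3}$. Lemma 8 now gives, in all cases,
$$ |\xi_k-Q(k)|\le Cu(n^2\beta m)^{-1/3}\le\frac{CA\log(2p)}{n^{1/2}p^{1/6}m^{1/3}} . $$

(ii) The upper bound follows from (i), since $p^{-1/6}\log(2p)$ is bounded. For the lower bound, (\ref{jacobi}) shows that $\xi_{1,n}$ has the Beta$(n,n)$ law, whose density is at most $C\sqrt n$. So it lies within $\delta n^{-1/2}$ of $L(1/n,1)$ with probability at most $C\delta$, for any $\delta>0$.

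(iii) For $(x_0,y_0)\in(0,1)^2$ and $L=L(x_0,y_0)$, put
$$ \chi(x_0,y_0)=\frac{\sqrt{4L(1-L)-(x_0-y_0)^2}}{2\pi L(1-L)} . $$
This function is continuous and positive, and the asserted limit is $(\sqrt2/\pi)\max_{\cal K}\chi^{-1}$. By (ii), (\ref{dens}) and the mean value theorem,
\begin{equation}\label{lin}
h(j-i,\xi_{i,j})-\min(i,j)=(1+o(1))\,n\,\chi\Big(\frac in,\frac jn\Big)\Big(\xi_{i,j}-L\Big(\frac in,\frac jn\Big)\Big),
\end{equation}
where the $o(1)$ tends to $0$ in probability, uniformly over $(i/n,j/n)\in{\cal K}$. The left side has modulus at most $\dev^*+1$. So Lemma 6 gives the upper bound.

For the lower bound, fix an interior point $(x_0,y_0)$ of ${\cal K}$, and let $t_0=L(x_0,y_0)$. The root $\zeta_*=\zeta(n(y_0-x_0),t_0)$ is $n$ times a fixed point of $\HH$. Take the disc ${\cal D}$ of Lemma 7 about $\zeta_*$, with $\varrho$ small and $\ell=\log n$. On ${\cal D}$, the quantities $\eta_0$, $|\zeta|$ and $|F_\lambda(\zeta)|$ are all of order $n$. So (\ref{vlow}) gives $e^{2v_{s_R}}\ge cn/R$, with $c$ depending on $(x_0,y_0)$, and Lemma 7 applies.

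At time $s_R(\zeta)$ we have $\eta=o(n)$, so $t=a(\zeta)/(1+a(\zeta))+o(1)$ by (\ref{im}). Hence, with probability tending to $1$, there is a point $(x,t)$ with $x\in\Z$ such that $(x/n,t)$ is within $O(\varrho)+o(1)$ of $(y_0-x_0,t_0)$, and
$$ k:=H(x,t)\ge h(x,t)+(\sqrt2-\epsilon)(\log n)/\pi . $$
Let $(i,j)$ be the $k$-th cell on the diagonal $x$. Since $k=h(x,t)+O(\log n)$ by Lemma 6, the point $(i/n,j/n)$ is close to $(x_0,y_0)$, and lies in ${\cal K}$ if $\varrho$ is small. Since $\xi_{i,j}<t$, the left side of (\ref{lin}) is at most $-(\sqrt2-\epsilon)(\log n)/\pi$. Let $\epsilon$ and $\varrho$ tend to $0$, and take the supremum over $(x_0,y_0)$. \qed

\section{Discussion and open problems}

The constant in Theorem 2 has a simple interpretation. By Lemma 5 and (\ref{v}), the error at a point has variance at most about $(\log d)/(2\pi^2)$. The mass of $\nu$ shows that there are effectively about $d^2$ points to consider. The maximum of $d^2$ independent Gaussian variables with this variance is asymptotic to $(\sqrt2/\pi)\log d$. Several finer questions remain open.

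\begin{itemize}
\item {\bf The second-order term.} For the square, the analogy with the Gaussian free field suggests a correction to $\dev(T)$ of order $\log\log n$, followed by tight fluctuations. Our errors are too large to detect this. We have also not optimized the term $2\log\log N$ in Theorem 2.

\item {\bf The corners.} Show that $\sqrt n\max e_{i,j}$ converges in law. The limit should be a functional of the GUE corners process.

\item {\bf Skew shapes.} Prove an analogue of Theorem 2 for skew diagrams. The removal rates are then no longer given by (\ref{kerov}), and our argument does not apply.
\end{itemize}

\end{document}
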